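\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}
\newcommand{\leb}{\operatorname{Leb}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}[Proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Proposition]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Exponential decay of correlations for almost every attractor]{Exponential decay of correlations for almost every attractor with a volume expanding dominated direction}
\author{Claude}
\date{Autonomous unpublished manuscript}

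\subjclass[2020]{37A25, 37C20, 37C40, 37D30}
\keywords{Dominated splitting, physical measure, Palis conjecture, recurrence, decay of correlations, robust transitivity}

\begin{abstract}
We consider attractors of $C^{1+}$ diffeomorphisms with a dominated splitting $E^{cs}\oplus E^{cu}$ for which $E^{cu}$ expands volume. No direction needs to be uniformly expanded or contracted, and nothing is assumed about individual Lyapunov exponents or hyperbolic times. We prove that, after almost every $C^\infty$ small perturbation, such an attractor has finitely many physical measures, that their basins cover Lebesgue almost all of its trapping region, and that up to a period they are exponentially mixing of all orders. As an application, these properties hold for almost every robustly transitive diffeomorphism and for almost every volume preserving diffeomorphism with a dominated splitting, in any dimension.
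\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

By the work of Sinai, Ruelle and Bowen, a uniformly hyperbolic attractor of a $C^2$ diffeomorphism carries a measure which describes Lebesgue almost every nearby orbit and which, up to a period, mixes exponentially fast; see \cite{Bow}. Palis \cite{P} conjectured that finitely many such \emph{physical measures} describe almost every orbit for a dense set of all smooth systems. The towers of Young \cite{Y} became the main tool for obtaining these measures, together with their rates of mixing, beyond uniform hyperbolicity.

For partially hyperbolic attractors the theory developed along two lines. Bonatti and Viana \cite{BV} treated splittings $E^{cs}\oplus E^u$ with mostly contracting center, and exponential decay of correlations was obtained for classes of such systems in \cite{Cas,D}. Alves, Bonatti and Viana \cite{ABV} treated splittings $E^s\oplus E^{cu}$ with non-uniform expansion along $E^{cu}$. In this second case the rate of mixing is controlled by the tail of hyperbolic times. Polynomial tails were handled by Alves and Pinheiro \cite{AP}. (Stretched) exponential tails were handled by Alves and Li \cite{AL}, who extended the work of Gou\"ezel \cite{G} on non-invertible maps. Yang \cite{Ya} then verified the exponential tail for diffeomorphisms with mostly expanding center. For a recent approach based on expansion on average, see \cite{COSY}.

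All these results assume some hyperbolicity in the central direction, and they leave open what happens for a typical system. The closest unconditional result is due to Tsujii \cite{T}: generic partially hyperbolic endomorphisms of surfaces have finitely many physical measures. Tsujii and Zhang \cite{TZ} studied perturbations of time-one maps of generic volume preserving Anosov flows in dimension three. In higher dimension, Avila, Crovisier and Wilkinson \cite{ACW} proved that stable ergodicity is $C^1$ dense among volume preserving partially hyperbolic diffeomorphisms. Each of these settings has a uniformly expanded direction. Robustly transitive diffeomorphisms need not have one \cite{BV}. What they always have, by Bonatti, D\'iaz and Pujals \cite{BDP}, is a dominated splitting with a volume expanding bundle.

The goal of this work is to show that this last property is enough, for almost every system, to give both the finiteness predicted by Palis and exponential decay of correlations. Since some Lyapunov exponents might vanish, we do not build a tower. We perturb the map, once and for all, by independent random translations at all small scales. When an orbit passes through a place that it visits only once, the translation there acts like independent noise and cancels the fine oscillations of a density. The main difficulty is to show that orbits which keep retracing themselves are exponentially rare. This is the tail estimate of the paper, and it is where domination and volume expansion are used. A renewal argument over the scales then gives the result.

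Several ingredients come from earlier work. Families with many independent parameters were used in this context by Tsujii \cite{T}, and finiteness under genuinely independent noise is due to Ara\'ujo \cite{Ar}. Recurrent orbits are the well known obstacle in the prevalence estimates of Kaloshin and Hunt \cite{KH}. We describe a repeated piece of orbit by a pointer to another occurrence, as Ornstein and Weiss did in \cite{OW}. Our windows are a two-sided version of the hyperbolic times of \cite{ABV}, and operator renewal equations were introduced in this area by Sarig \cite{Sa}.

\subsection{Attractors with a dominated splitting}

Let $M$ be a closed Riemannian manifold of dimension $d\ge2$, and let $\leb$ be its normalized volume. A diffeomorphism is $C^{1+}$ if it is $C^{1+\alpha}$ for some $0<\alpha\le 1$.

\begin{Definition}
A set $K$ is an \emph{attractor} of $f$ if $K=\bigcap_{n\ge0}f^n(U)$ for a nonempty open set $U$ with $f(\overline U)\subset U$, called a \emph{trapping region}. Transitivity is not required, and $K=M$ is allowed.
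\end{Definition}

\begin{Definition}
An attractor $K$ has a \emph{volume expanding dominated direction} if there are a continuous invariant splitting $T_KM=E^{cs}\oplus E^{cu}$ and constants $C>0$, $0<\lambda<1$ such that, for all $x\in K$ and $n\ge1$,
\[
\|Df^n|E^{cs}_x\|\cdot\|(Df^n|E^{cu}_x)^{-1}\|\le C\lambda^n
\qquad\text{and}\qquad
|\det (Df^n|E^{cu}_x)|^{-1}\le C\lambda^n .
\]
\end{Definition}

Thus $E^{cu}$ may contain contracted vectors and $E^{cs}$ may contain expanded ones.

\subsection{Almost every diffeomorphism}

In Section~\ref{ss.pert} we define a compactly supported probability measure $\PP$ on the group of volume preserving $C^\infty$ diffeomorphisms of $M$. It depends only on $M$, and it can be chosen with support in any given $C^\infty$ neighborhood of the identity.

\begin{Definition}
A property holds for \emph{almost every diffeomorphism} if, for \emph{every} $C^{1+}$ diffeomorphism $f_0$, it holds for $f=h\circ f_0$ for $\PP$ almost every $h$.
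\end{Definition}

This is prevalence in the sense of \cite{HSY}, with composition in place of addition. Such a property is $C^r$ dense for every $1<r\le\infty$, both among all diffeomorphisms and among the volume preserving ones.

The \emph{basin} of a $g$-invariant probability measure $\mu$ is the set of points $x$ for which $\frac1n\sum_{j<n}\delta_{g^j(x)}$ converges weakly to $\mu$. The measure is \emph{physical} if its basin has positive volume. We write $\|\cdot\|_\eta$ for the $\eta$-H\"older norm.

\begin{maintheorem}\label{t.A}
Almost every diffeomorphism $f$ has the following property. Let $K$ be an attractor of $f$ with a volume expanding dominated direction and trapping region $U$. Then there are $q\ge1$ and physical measures $\mu_1,\dots,\mu_s$ of $g=f^q$, supported in $K$ and permuted by $f$, such that:
\begin{enumerate}
\item their basins $B_1,\dots,B_s$ cover Lebesgue almost all of $U$;
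\item for H\"older continuous $\varphi,\psi$, with $\varphi$ compactly supported in $U$, there is $c>0$ such that
\[
\int\varphi\,(\psi\circ g^n)\,d\leb=\sum_{i=1}^s\int_{B_i}\varphi\,d\leb\int\psi\,d\mu_i+\mathcal O(e^{-cn});
\]
\item for each $p\ge2$ and $0<\eta\le1$ there are $C,c>0$ such that, for every $i$, all $n_1\le\dots\le n_p$ and all $\eta$-H\"older $\psi_1,\dots,\psi_p$,
\[
\Big|\int\prod_{j=1}^p\psi_j\circ g^{n_j}\,d\mu_i-\prod_{j=1}^p\int\psi_j\,d\mu_i\Big|
\le Ce^{-c\min_j(n_{j+1}-n_j)}\prod_{j=1}^p\|\psi_j\|_\eta .
\]
\end{enumerate}
\end{maintheorem}

The proof occupies Sections~\ref{s.prelim} to~\ref{s.phys}. The physical measures of $f$ itself are the averages of the $\mu_i$ over the cycles of the permutation.

Theorem~\ref{t.A} dispenses with the three hypotheses of \cite{AL}: uniform contraction, non-uniform expansion and the tail of hyperbolic times. In exchange it assumes volume expansion and applies to almost every map. We do not prove that the good maps contain an open dense set, that $s=1$, or that the $\mu_i$ are hyperbolic. Stochastic stability, which is also part of the conjecture in \cite{P}, is not addressed.

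\subsection{Statistical properties}

The case $p=2$ of item (3) is exponential decay of correlations for H\"older observables. Bj\"orklund and Gorodnik \cite{BG} proved that exponential mixing of all orders, as in item (3), implies the Central Limit Theorem. This gives the following.

\begin{maincorollary}[Central Limit Theorem]\label{c.B}
In the setting of Theorem~\ref{t.A}, let $\psi$ be real and H\"older continuous with $\int\psi\,d\mu_i=0$. Then $n^{-1/2}\sum_{j<n}\psi\circ g^j$ converges in distribution, with respect to $\mu_i$, to a centered normal law, possibly degenerate.
\end{maincorollary}

A diffeomorphism is \emph{robustly transitive} if all diffeomorphisms in some $C^1$ neighborhood of it are transitive. The next result is deduced in Section~\ref{s.appl}.

\begin{maincorollary}\label{c.C}
Almost every diffeomorphism $f$ has the following properties.
\begin{enumerate}
\item If $f$ is robustly transitive, the conclusions of Theorem~\ref{t.A} hold with $U=M$.
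\item If $f$ preserves volume and has a nontrivial dominated splitting on $M$, then volume has finitely many ergodic components for some power of $f$, and each of them is exponentially mixing of all orders.
\end{enumerate}
\end{maincorollary}

\section{Preliminary results}\label{s.prelim}

The letter $C$ denotes constants which may change from line to line. They do not depend on the scale $k$, on the length of the orbits or on the random parameters. We use three sequences of scales,
\[
\delta_k=\exp(-2^k),\qquad s_k=\delta_k^{\log k},\qquad \sigma_k=s_k^2 ,\qquad k\ge k_*,
\]
where $k_*$ is large. They are the width of the perturbations, their amplitude, and the resolution at which measures are observed.

\subsection{The perturbations}\label{ss.pert}

Fix a finite atlas of volume preserving charts. For each $k\ge k_*$ let $X_k$ be a maximal $\delta_k$-separated subset of $M$. For $a\in X_k$ choose divergence free vector fields $V_{k,a,1},\dots,V_{k,a,d}$ which equal the coordinate fields of one of the charts on $B(a,3\delta_k)$, vanish outside $B(a,4\delta_k)$, and have $C^r$ norms $\mathcal O(\delta_k^{-r})$ for every $r$. They are obtained by cutting off linear stream functions.

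Let $\theta_{k,a}\in\mathbb R^d$ be independent random vectors with a common smooth density supported in the unit ball. Let $h_{k,a}$ be the time-one map of $s_k\sum_j\theta_{k,a}^jV_{k,a,j}$. Let $h_k$ be the composition of the $h_{k,a}$, $a\in X_k$, in a fixed order, and set
\[
h=\lim_{k\to\infty}h_{k_*}\circ h_{k_*+1}\circ\dots\circ h_k .
\]
Each point is moved by boundedly many of the $h_{k,a}$ with given $k$. Hence $h_k$ is $\mathcal O(s_k\delta_k^{-r})$ close to the identity in $C^r$, and these bounds are summable for every $r$. So $h$ is a volume preserving $C^\infty$ diffeomorphism, as close to the identity as we wish if $k_*$ is large. We let $\PP$ be its law.

The maps applied before $h_{k,a}$ move points by $\mathcal O(s_k)$, which is much less than $\delta_k$. This gives two properties.
\begin{enumerate}
\item[(N$_1$)] Outside $B(a,5\delta_k)$, the map $h$ does not depend on $\theta_{k,a}$.
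\item[(N$_2$)] On $B(a,2\delta_k)$ we have $h(y)=G(G'(y)+s_k\theta_{k,a})$, the sum being taken in the chart. Here $G$ and $G'$ do not depend on $\theta_{k,a}$, and they and their inverses are uniformly bounded in $C^2$.
\end{enumerate}
For each $y\in M$ we choose, in a Borel way, a point of $X_k$ within $\delta_k$ of $y$, and call it the \emph{$k$-site} of $y$.

We also fix nested finite Borel partitions $\cP_k$ of $M$ whose \emph{cells} have diameter at most $\sigma_k$ and volume at least $\sigma_k^d/C$. They are obtained by dyadic subdivision of a smooth cubulation. A \emph{$k$-kick} is a diffeomorphism at $C^2$ distance at most $C_0\sigma_k$ from the identity, where $C_0$ depends only on $M$ and is specified in Section~\ref{s.exc}.

\subsection{Cone fields}\label{ss.cones}

Fix a $C^{1+\alpha}$ diffeomorphism $f_0$ and write $f=h\circ f_0$. Suppose that for one value of the parameters $f$ has an attractor $K$ as in Theorem~\ref{t.A}. For $j$ large, choose a finite union of cells $\Omega$ with
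\[
f^{j+1}(\overline U)\subset\operatorname{int}\Omega\quad\text{and}\quad\overline\Omega\subset f^j(U).
\]
We measure vectors in a metric adapted to the domination \cite{Gou}. Then there are narrow cone fields $C^{cs}$ and $C^{cu}$ on a neighborhood of $\overline\Omega$, a Lipschitz function $\chi$ on $M$, and constants $0<c<1$ and $\gamma>0$, such that the following holds on that neighborhood for all maps $g$ which are $C^1$ close to $f$.
\begin{enumerate}
\item[(H$_1$)] $g(\overline\Omega)\subset\operatorname{int}\Omega$. The field $C^{cu}$ is strictly forward invariant and $C^{cs}$ is strictly backward invariant.
\item[(H$_2$)] $\|Dg(x)v\|\le e^{\chi(x)-3c}\|v\|$ if $v$ and $Dg(x)v$ lie in $C^{cs}$, and $\|Dg(x)v\|\ge e^{\chi(x)+3c}\|v\|$ if $v\in C^{cu}$.
\item[(H$_3$)] Any composition of $n$ such maps expands the volume of the $u$-dimensional planes in $C^{cu}$ by at least $e^{\gamma n}/C$, where $u=\dim E^{cu}$.
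\end{enumerate}
Choose $k_1$ large and let the finitely many parameters of levels $k<k_1$ vary in a small open set. Then (H$_1$)--(H$_3$) hold for $f$, and for $f$ followed by any $k$-kick with $k\ge k_1$, whatever the remaining parameters are.

There are countably many sets $\Omega$, and the open sets of parameters can be taken from a countable base. Moreover, each compact subset of $U$ is sent into $\operatorname{int}\Omega$ by an iterate of $f$, and this iterate takes H\"older densities to H\"older densities. So it suffices to do the following. We fix $\Omega$ and the parameters of levels $k<k_1$, we assume (H$_1$)--(H$_3$) as above, and we prove almost surely the conclusions of Theorem~\ref{t.A} with $\Omega$ in place of $U$. From now on $\EE$ is the expectation over the remaining parameters.

\subsection{Orbit segments and bounded distortion}

Given $k$-kicks $\kappa_t$, put $g_t=\kappa_t\circ f$. A \emph{segment} on an integer interval $I=[t_1,t_2]$ is a sequence $z=(z_t)_{t\in I}$ with $z_{t+1}=g_t(z_t)$. The distance between two segments on $I$ is $\max_t\dist(z_t,z'_t)$. Write $|I|=t_2-t_1$, $g_I=g_{t_2-1}\circ\dots\circ g_{t_1}$ and
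\[
J(z)=\|\wedge^uDg_I(z_{t_1})\|.
\]
For segments near $\overline\Omega$, domination makes $J(z)$ comparable to the Jacobian of $g_I$ on any $u$-plane in $C^{cu}$. Hence, if $zz'$ is a concatenation,
\begin{equation}\label{e.J}
J(z)\ge e^{\gamma|I|}/C,\qquad J(zz')\ge J(z)J(z')/C.
\end{equation}
Any two segments, even with different $k$-kicks, satisfy
\begin{equation}\label{e.prop}
\dist(z_{t+j},z'_{s+j})\le e^{C|j|}\big(\dist(z_t,z'_s)+\sigma_k\big)
\end{equation}
whenever both sides are defined.

Cover $\overline\Omega$ by finitely many product charts whose horizontal discs are tangent to $C^{cu}$ and whose vertical discs are tangent to $C^{cs}$. We use them in such a way that each disc extends a definite distance beyond the points under consideration. Let $W$ be a horizontal disc and $D$ a vertical one. The left end of $I$ is \emph{pinned} if we only consider segments with $z_{t_1}\in W$. The right end is pinned if we only consider segments with $z_{t_2}\in D$. An end which is not pinned is \emph{free}. When at most one end is pinned, we define a measure on segments by
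\[
d\nu_I=\begin{cases}
d\leb(z_{t_1})&\text{if both ends are free},\\
d\leb_W(z_{t_1})&\text{if the left end is pinned},\\
|\det Dg_I(z_{t_1})|^{-1}\,d\leb_D(z_{t_2})&\text{if the right end is pinned}.
\end{cases}
\]

\begin{Definition}
A segment $z$ has \emph{defect at most $\Delta\ge0$} if there are numbers $S_t$, $t\in I$, with $|S_{t+1}-S_t-\chi(z_t)|\le2c$, such that $S_t\le S_e+\Delta$ for all $t\in I$ and every free end $e$.
\end{Definition}

\begin{Lemma}\label{l.tube}
Let $r>0$ be small, $|I|r^\alpha\le1$, and let $z$ be a segment on $I$ in $\overline\Omega$. Then $J$ is comparable to $J(z)$ on the ball of radius $10r$ around $z$. If both ends are pinned, this ball contains no other segment. If at most one end is pinned, then:
\begin{enumerate}
\item this ball has $\nu_I$ measure at most $C/J(z)$;
\item if $z$ has defect at most $\Delta$, the ball of radius $r/5$ around $z$ has $\nu_I$ measure at least $r^de^{-d\Delta}/(CJ(z))$.
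\end{enumerate}
\end{Lemma}

\begin{proof}
Choose an invariant splitting $F_t\oplus E_t$ along $z$, with $F_t\subset C^{cu}$ and $E_t\subset C^{cs}$, and corresponding charts $(x_t,y_t)$ centered at $z_t$. At a pinned end we arrange that $W=\{y_{t_1}=0\}$, or that $D=\{x_{t_2}=0\}$. After a cut-off outside a ball of radius $Cr$, each $g_t$ becomes a block diagonal linear map plus a term with Lipschitz constant $\mathcal O(r^\alpha)$.

Take any numbers $S_t$ with $|S_{t+1}-S_t-\chi(z_t)|\le2c$, and multiply the coordinates at time $t$ by $e^{-S_t}$. By (H$_2$) the linear parts now contract $E_t$ by $e^{-c}$ and expand $F_t$ by $e^c$. By the contraction principle, each pair of boundary values $(y_{t_1},x_{t_2})$ determines a unique orbit of the modified maps. In the original coordinates it satisfies
\begin{equation}\label{e.bvp}
|(x_t,y_t)|\le C\big(e^{S_t-S_{t_1}}|y_{t_1}|+e^{S_t-S_{t_2}}|x_{t_2}|\big).
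\end{equation}
This gives the assertion for two pinned ends.

Along any such orbit, the images of $F_{t_1}$ stay within angle $\mathcal O(r^\alpha)$ of $F_t$. So $|\det\partial x_{t_2}/\partial x_{t_1}|$ is comparable to $J(z)$, the accumulated distortion being $\exp\mathcal O(|I|r^\alpha)$. It follows that $\nu_I$ has density comparable to $1/J(z)$ with respect to the free boundary values. When the right end is pinned, one uses that $|\det Dg_I|$ is comparable to the product of this determinant and $|\det\partial y_{t_2}/\partial y_{t_1}|$, the latter taken with $x_{t_2}$ fixed.

Segments in the ball of radius $10r$ have boundary values $\mathcal O(r)$, which proves (1). By \eqref{e.bvp}, free boundary values smaller than $re^{-\Delta}/C$ give true segments within $r/5$ of $z$. This proves (2).
\end{proof}

\section{Partition of recurrent orbits}\label{s.part}

In this section and the next, $k$ is large and $2^k\le T\le5^k$. The notation $o(T)$ refers to $k\to\infty$ and is uniform in everything else. We consider two segments of length $T$ in $\Omega$, each with its own $k$-kicks, and list their points consecutively as $z_0,\dots,z_{2T+1}$. We call them the two \emph{orbits}.

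An \emph{$\eta$-neighbor} of a time $t$ is a time $s\ne t$ with $\dist(z_s,z_t)\le\eta$. Let $R(\eta)$ be the set of times having a later $\eta$-neighbor. A time is \emph{isolated} if it has no $\delta_k^{1/2}$-neighbor. The pair of orbits is \emph{$\varepsilon$-recurrent} if at most $\varepsilon T$ times are isolated.

Our aim is to cut a recurrent pair into long steps, and to find among them many steps which are copies of other pieces of the orbits. We shall repeatedly use the following observation.

\begin{Lemma}\label{l.count}
For any set of times $Y$ and any $\eta>0$, at most $C|Y|$ times have a later $\eta$-neighbor but no later $\eta$-neighbor outside $Y$. The same holds with ``later'' replaced by ``earlier'', or omitted.
\end{Lemma}

\begin{proof}
Those times which are not in $Y$ give an $\eta$-separated set of points, each within $\eta$ of some $z_y$ with $y\in Y$. A ball of radius $\eta$ contains boundedly many $\eta$-separated points.
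\end{proof}

\subsection{Choice of a scale}

Let $N$ be the largest power of $2$ not exceeding $k^{1/20}$. For a level $i$ put
\[
b=2^i,\qquad B=Nb,\qquad\delta=\delta_i=e^{-b},\qquad\delta'=e^{-N^3b}.
\]
When $a$ is a power of $2$, cut each orbit into consecutive blocks of length $a$, the last of which may be incomplete. Let $\chi_a(t)$ be the average of $\chi$ over the block containing $t$.

Consider the $N^{10}$ levels $i=\lceil k/4\rceil+5j\log_2N$, $0\le j<N^{10}$. They are all at most $k/3$. As $j$ varies, the sets $R(\delta^{1/4})\setminus R(\delta')$ are pairwise disjoint and the functions $\chi_b-\chi_{N^2b}$ are pairwise orthogonal. So we can fix one of these levels $i$ for which
\begin{equation}\label{e.pigeon}
|R(\delta^{1/4})\setminus R(\delta')|\le CTN^{-10},\qquad
\sum_t\big(\chi_b(t)-\chi_{N^2b}(t)\big)^2\le CTN^{-10}.
\end{equation}
Note that $B^2=o(T)$, that $\log T=o(b)$, and that $\sigma_k$ and $\delta_k^{1/2}$ are much smaller than $\delta'$.

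By averaging, there is $\tau\in[-c,c]$ such that $|\chi_{N^2b}(t)-\tau|\ge N^{-1/2}$ for all but $o(T)$ times. Let $\operatorname{sgn}(t)\in\{-1,1\}$ be the sign of $\chi_{N^2b}(t)-\tau$, with $\operatorname{sgn}(t)=1$ when this number vanishes.

\begin{Definition}
A time $t$ is \emph{regular} if $|\chi_{N^2b}(t)-\tau|\ge N^{-1/2}$, the interval $[t-10B/c,t+10B/c]$ lies in one complete block of length $N^2b$, and $|\chi_b-\chi_{N^2b}|\le1/N$ on this interval.
\end{Definition}

By \eqref{e.pigeon}, at most $CTN^{-8}/b$ blocks of length $b$ violate the last inequality, and each of them affects $\mathcal O(Nb)$ times. Hence only $o(T)$ times are irregular.

\begin{Lemma}\label{l.sign}
Let $t$ and $s$ be regular. If $|t'-t|\le2B/c$ and $\dist(z_{t'},z_s)\le(\delta')^{1/2}$, then $\operatorname{sgn}(t)=\operatorname{sgn}(s)$.
\end{Lemma}

\begin{proof}
By \eqref{e.prop}, the averages of $\chi$ over $[t',t'+B)$ and $[s,s+B)$ differ by less than $1/N$. They are within $C/N$ of $\chi_{N^2b}(t)$ and $\chi_{N^2b}(s)$ respectively. These two numbers are at distance at least $N^{-1/2}$ from $\tau$, so they lie on the same side of it.
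\end{proof}

\subsection{The partition}

On each orbit define a \emph{height} $S_t$, equal to zero at the first time, by
\[
S_{t+1}-S_t=\chi(z_t)-\tau+c\operatorname{sgn}(t).
\]
These increments are within $2c$ of $\chi(z_t)$. We cut the orbit into \emph{steps} as follows. The first step starts at level $0$. A step starting at level $l\in B\mathbb Z$ ends at the first time when $S_t\ge l+B$ or $S_t\le l-B$. It is an \emph{up-step} or a \emph{down-step} accordingly, and the next step starts at level $l+B$ or $l-B$. The final, incomplete, step of each orbit is declared a down-step. The \emph{times of a step} $[t_1,t_2]$ are those with $t_1\le t<t_2$. Complete steps have length at least $B/C$, so there are $\mathcal O(T/B)$ steps.

Let $t$ be regular. On $[t-10B/c,t+10B/c]$ the height moves in the direction $\operatorname{sgn}(t)$ with speed at least $c$, up to an error $\mathcal O(b)$. Therefore:
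\begin{itemize}
\item[($*$)] every step meeting $[t-5B/c,t+5B/c]$ is complete, has length at most $2B/c$ and has direction $\operatorname{sgn}(t)$; if it is a down-step, the height in it exceeds its starting level by at most $Cb$.
\end{itemize}
A step is \emph{regular} if one of its times is regular. The other steps have total length $o(T)$.

A down-step starting at level $l$ is \emph{matched} with the first later up-step of the same orbit which ends at level $l$, if there is one. This is the usual matching of parentheses. The unmatched up-steps are those which reach a new maximal level. To each down-step and each unmatched up-step we associate an interval, its \emph{window}.
\begin{itemize}
\item For a matched down-step, the window runs from its start to the end of its match. Both ends are free.
\item For an unmatched down-step, the window runs from its start to the end of the orbit. The right end is pinned.
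\item For an unmatched up-step, the window runs from the start of the orbit to the end of the step. The left end is pinned.
\end{itemize}
Here the orbit is pinned on the horizontal disc through its first point and on the vertical disc through its last point.

In each case, all levels strictly inside the window are at least $B$ below the level of its free ends. During any step the height stays below the starting level plus $B+C$. So the orbit has on this window defect at most
\begin{equation}\label{e.defect}
\Delta=\begin{cases}Cb&\text{for an up-step or a regular down-step},\\ 2B&\text{for any other down-step}.\end{cases}
\end{equation}

Finally we give labels to the steps.
\begin{itemize}
\item A regular down-step is \emph{fresh} if none of its times is in $R(\delta^{1/2})$.
\item A regular down-step is \emph{repeated} if one of its times has a later regular $(\delta')^{1/2}$-neighbor.
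\item All other down-steps are \emph{bad}.
\item A regular unmatched up-step is \emph{repeated} if one of its times has an earlier regular $(\delta')^{1/2}$-neighbor.
\end{itemize}
By \eqref{e.prop}, each repeated step has a \emph{shift} $v\neq0$ such that
\begin{equation}\label{e.shift}
\dist(z_t,z_{t+v})\le(\delta')^{1/3}\quad\text{for all $t$ in the step}.
\end{equation}
For an up-step $v<0$. For a down-step $v>0$, and by Lemma~\ref{l.sign} and ($*$) all the times $t+v$ are times of down-steps.

\subsection{Estimates on the steps}

\begin{Proposition}\label{p.part}
There is $\varepsilon_0>0$ such that, for $k$ large and every $\varepsilon_0$-recurrent pair, the bad steps have total length $o(T)$ and the repeated steps have total length at least $\varepsilon_0T$.
\end{Proposition}

\begin{proof}
Let $L$ be a regular bad step. It has a time $t\in R(\delta^{1/2})$. Let $Y$ be the set of times within $10B/c$ of an end of an orbit. By Lemma~\ref{l.count} we may discard $\mathcal O(B)$ steps, of total length $\mathcal O(B^2)=o(T)$, and assume the following: each time within $B$ of $L$ which lies in $R(\delta^{1/2})$, or in $R(\delta')$, has a corresponding later neighbor outside $Y$.

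By \eqref{e.prop}, the $b/C$ times following $t$ are in $R(\delta^{1/4})$. By \eqref{e.pigeon}, the number of steps $L$ for which none of these times is in $R(\delta')$ is at most $CTN^{-10}/b$. Such steps have total length $\mathcal O(TN^{-9})$. For the other steps $L$, inequality \eqref{e.prop} shows that every time of $L$ is in $R((\delta')^{1/2})$. Since $L$ is not repeated, all the later $(\delta')^{1/2}$-neighbors of these times are irregular. By Lemma~\ref{l.count} there are only $o(T)$ such times. This proves the first assertion.

Let $T_-$ be the total length of the down-steps. We distinguish two cases.

\emph{Suppose $T_-\ge4\varepsilon_0T$.} The points at the times of fresh steps are pairwise more than $\delta^{1/2}$ apart. Each such time which is not isolated has a $\delta_k^{1/2}$-neighbor $s$. This neighbor is necessarily earlier, and distinct times have distinct neighbors. If $s$ is regular then, by Lemma~\ref{l.sign}, it is a time of a down-step. That step is not fresh, because $s$ has a later neighbor. Thus the total length of the fresh steps exceeds that of the repeated down-steps by at most $\varepsilon_0T+o(T)$. The repeated down-steps therefore have total length at least $\frac32\varepsilon_0T-o(T)$.

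\emph{Suppose $T_-<4\varepsilon_0T$.} There are at most $C\varepsilon_0T/B$ down-steps, and regular steps have length at most $2B/c$. So the down-steps and the matched up-steps together have length at most $C\varepsilon_0T+o(T)$.

The points at times with no earlier $\delta'$-neighbor are pairwise more than $\delta'$ apart. Those which are not isolated have distinct later $\delta_k^{1/2}$-neighbors. Hence at least $T-\varepsilon_0T/2$ times have an earlier $\delta'$-neighbor. By Lemma~\ref{l.count}, all but $o(T)$ of them are regular and have a regular earlier $\delta'$-neighbor. If $\varepsilon_0$ is small, at least $T/2$ of them lie in unmatched up-steps, and these steps are repeated.
\end{proof}

\section{Tail of recurrent orbits}\label{s.tail}

In this section we prove the following estimate.

\begin{Proposition}\label{p.tail}
There is $\gamma_0>0$ such that, for $k$ large, $2^k\le T\le5^k$ and any two deterministic sequences of $k$-kicks,
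\[
\EE\,(\leb\times\leb)\{(x,x')\in\Omega^2:\text{the orbits of $x,x'$ are $\varepsilon_0$-recurrent}\}\le e^{-\gamma_0T}.
\]
\end{Proposition}

The \emph{pattern} of a recurrent pair consists of the level $i$, the steps, their directions and labels, the list of the regular ones, and the shifts. There are at most $\exp\mathcal O(TB^{-1}\log T)=e^{o(T)}$ patterns, so we may fix one.

By the area formula, the volume of a set of orbits is at most a constant times
\[
\iint\ \sum_z\frac1{J(z)}\;dW\,dD .
\]
Here we integrate over the horizontal discs $W$ and the vertical discs $D$ of our charts, and we sum over the orbits of the set which start on $W$ and end on $D$. So we also fix discs $W$ and $D$ for each of the two orbits. It suffices to show that
\begin{equation}\label{e.goal}
\EE\sum_{(z,z')}\frac1{J(z)J(z')}\le e^{-\gamma\varepsilon_0T+o(T)},
\end{equation}
where the sum is over the pinned pairs with the given pattern. We then take $\gamma_0=\gamma\varepsilon_0/2$.

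\subsection{Weighted covers}

We reveal the two orbits in stages. At each stage we have finitely many \emph{open intervals}, meaning time intervals on which the orbit has been revealed. An end of an open interval is pinned when it is designated as the start or the end of an orbit, as in the definition of windows. A \emph{configuration} is a choice of a segment in $\overline\Omega$ on each open interval which respects the pins and the conditions imposed so far. These conditions will involve revealed times only, and every pair in \eqref{e.goal} will satisfy them.

Put $r=\delta^2$. A \emph{box} is a product, over the open intervals, of sets of segments of diameter less than $r$. Its \emph{weight} is the product of the suprema of $1/J$ on its factors. Let $Z$ be the infimum of the total weight of the finite covers of the set of configurations by boxes. We take all conditions closed, so that $Z$ is a Borel function of the parameters. At the outset there is no open interval and $Z=1$.

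We use three operations.
\begin{enumerate}
\item[(O$_1$)] \emph{Open an interval consisting of a single time.} This multiplies $Z$ by at most $Cr^{-d}$.
\item[(O$_2$)] \emph{Merge two open intervals with a common end}, requiring that the segments agree there. By \eqref{e.J} this multiplies $Z$ by at most $C$.
\item[(O$_3$)] \emph{Enlarge an open interval $I$ to the window $I'$ of a step.}
\end{enumerate}

We first treat all down-steps, from the latest to the earliest. When we come to a down-step $L$, all later down-steps and their matches have been revealed. By merging, or by using (O$_1$), we obtain a single open interval $I$. It runs from the end of $L$ to the start of its match, or to the end of the orbit if $L$ is unmatched. We enlarge $I$ to the window $I'$ of $L$.

We then treat the unmatched up-steps, from the earliest to the latest. When we come to such a step $L$, all earlier times have been revealed. We merge those in the same orbit into an interval $I$ with pinned left end, and enlarge it to the window $I'=I\cup L$.

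In both cases we impose that the segment on $I'$ has defect at most $\Delta$, as in \eqref{e.defect}. If $L$ is repeated we impose \eqref{e.shift}. If $L$ is fresh we impose that the point at each of its times is at distance at least $\delta^{1/2}$ from all later revealed points.

Finally we merge the remaining intervals of each orbit. By Lemma~\ref{l.tube}, each box then contains at most one pinned pair. So the final value of $Z$ bounds the sum in \eqref{e.goal}. The total number of operations is $\mathcal O(T/B)$.

\subsection{The cost of a step}

\begin{Lemma}\label{l.step}
An operation \textup{(O$_3$)} for a step $L$ multiplies $\EE Z$ by at most $Cs_i^{-3d}e^{d\Delta}\,\omega(L)$, where
\[
\omega(L)=\begin{cases}e^{-\gamma|L|}&\text{if $L$ is repeated},\\ e^{C|L|}&\text{if $L$ is bad},\\ 1&\text{otherwise}.\end{cases}
\]
\end{Lemma}

\begin{proof}
Fix a box before the operation, and let $1/J_I$ be the weight of its factor on $I$. Let $\cE$ be the set of segments on $I'$ occurring in new configurations which extend configurations in this box. Let $\cE^+$ be its $r$-neighborhood among segments on $I'$.

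Take a maximal $2r/5$-separated subset of $\cE$. The balls of radius $2r/5$ around its elements cover $\cE$, and the open balls of radius $r/5$ are disjoint. By Lemma~\ref{l.tube}(2), we can cover $\cE$ by sets of diameter less than $r$ with total weight at most
\begin{equation}\label{e.convert}
Cr^{-d}e^{d\Delta}\,\nu_{I'}(\cE^+).
\end{equation}
We keep the other factors of the box, so it remains to compare $\nu_{I'}(\cE^+)$ with $1/J_I$. We shall use that the restrictions to $I$ of the elements of $\cE^+$ form a set $\cE_I$ of diameter at most $3r$. In particular $\nu_I(\cE_I)\le C/J_I$.

If $L$ is a matched down-step, we simply forget its match. Indeed, $\nu_{I'}(\cE^+)$ is at most the $\nu_{L\cup I}$ measure of the restrictions to $L\cup I$. For any down-step, identifying a segment on $L\cup I$ with its restriction to $I$, we have
\begin{equation}\label{e.prepend}
d\nu_{L\cup I}=|\det Dg_L|^{-1}\,d\nu_I .
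\end{equation}

\emph{Up-steps which are not repeated.} Both $\nu_{I'}$ and $\nu_I$ are given by $\leb_W$. So $\nu_{I'}(\cE^+)\le\nu_I(\cE_I)\le C/J_I$.

\emph{Bad steps.} By \eqref{e.prepend} we have $\nu_{I'}(\cE^+)\le Ce^{C|L|}/J_I$.

\emph{Repeated steps.} Starting from a newly revealed time $t$ of $L$, apply \eqref{e.shift} to $t,t+v,t+2v,\dots$ until the sequence reaches a time which was revealed before the operation. This does happen. For an up-step all earlier times have been revealed. For a down-step the shifted times belong to $L$ or to later down-steps. The accumulated error is at most $T(\delta')^{1/3}<r$. Hence the restrictions of $\cE^+$ to $L\cup I$ form a set of diameter at most $10r$. Lemma~\ref{l.tube}(1) and \eqref{e.J} give $\nu_{I'}(\cE^+)\le Ce^{-\gamma|L|}/J_I$.

\emph{Fresh steps.} Here we average. Write $L=[t_0,t_1]$. Split the new configurations according to the $i$-site $a$ of $f_0(z_{t_1-1})$, which has at most $C\delta^{-d}$ values, and fix $a$. By freshness, $f_0(z_t)$ is outside $B(a,10\delta)$ for all the other times $t$ of $L$. The same is true for all times revealed before the operation, since they are all later than $t_1-1$.

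Fix all parameters except $\theta_{i,a}$. Consider the old configurations whose images under $f_0$ avoid $B(a,10\delta)$. By (N$_1$), this set and the function $J$ on it do not depend on $\theta_{i,a}$. We can therefore cover it independently of $\theta_{i,a}$, with total weight arbitrarily close to its infimum. This infimum is at most $Z$ for every value of $\theta_{i,a}$.

Apply \eqref{e.convert} to one box of this cover, using only the new configurations with site $a$. The set $\cE_I$ lies in a ball of radius $3r$ which does not depend on $\theta_{i,a}$, and neither does $\nu_I$ on this ball. Every element of $\cE^+$ satisfies
\begin{equation}\label{e.avoid}
f_0(z_t)\notin B(a,5\delta)\ \text{ for }t_0\le t<t_1-1,\qquad f_0(z_{t_1-1})\in B(a,2\delta).
\end{equation}
Restrict $\leb$ to the initial points $z_{t_0}$ satisfying \eqref{e.avoid}, and let $\rho$ be the density of its image under $z_{t_0}\mapsto f_0(z_{t_1-1})$. By (N$_1$), $\rho$ does not depend on $\theta_{i,a}$, and $\int\rho\le1$. By (N$_2$), the product of $|\det Dg_L|^{-1}$ and the indicator of \eqref{e.avoid} is, as a function of $z_{t_1}$, at most
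\[
C\rho\Big((G')^{-1}\big(G^{-1}\kappa_{t_1-1}^{-1}(z_{t_1})-s_i\theta_{i,a}\big)\Big).
\]
For every $z_{t_1}$, the average of this expression over $\theta_{i,a}$ is at most $Cs_i^{-d}$. By \eqref{e.prepend}, the average of $\nu_{I'}(\cE^+)$ is at most $Cs_i^{-d}/J_I$.

We sum over the boxes and over $a$. Since $r^{-d}$ and $\delta^{-d}$ are at most $s_i^{-d}$, the lemma follows.
\end{proof}

Now we complete the proof of Proposition~\ref{p.tail}. We have $\log(1/s_i)\le b\log k$, and there are $\mathcal O(T/(Nb))$ operations. So the factors $C$, $r^{-d}$ and $s_i^{-3d}$ contribute $\exp\mathcal O(T\log k/N)=e^{o(T)}$. By \eqref{e.defect}, the sum of the defects is $\mathcal O(T/N)$ plus $2B$ times the number of irregular steps, and this is $o(T)$. By Proposition~\ref{p.part}, the product of the $\omega(L)$ is at most $e^{-\gamma\varepsilon_0T+o(T)}$. This gives \eqref{e.goal}. \qed

\section{Excursions to small scales}\label{s.exc}

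We consider operators on finite signed measures on $\Omega$, with the total variation norm. From now on $k$ is so large that $\Omega$ is a union of cells of $\cP_k$, and only cells contained in $\Omega$ are considered. Let $P_k$ be the projection which spreads the mass of each cell of $\cP_k$ uniformly over that cell, and let $Q_k=I-P_k$. Then $\|P_k\|=1$ and $P_kP_{k+1}=P_{k+1}P_k=P_k$.

Choose finitely many vector fields spanning $TM$. Let $\kappa$ be, with probability $1/2$, the identity, and otherwise the time-one map of a linear combination of these fields whose coefficients are uniform in a ball of radius $C\sigma_k$. For suitable constants $C_0$ and $C_1$ depending only on $M$, the map $\kappa$ is a $k$-kick and
\begin{equation}\label{e.kick}
|Q_k\delta_x|\le C_1\cdot(\text{the law of }\kappa(x))\qquad\text{for all }x .
\end{equation}
Fix an integer $m$ with $C_1^2e^{-\gamma_0m}\le e^{-6}$, and let $\cL=(f^m)_*$. Thus $\|\cL\|=1$.

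Fix also $p\ge0$. A sequence of functions $w=(w_1,\dots,w_n)$ is \emph{$k$-admissible} if at most $p$ of them differ from $1$, and each of these is the indicator of a cell of some $\cP_l$ with $l\le k$. Define the \emph{excursion operator}
\[
A_k^w(n)=w_n\cL\,Q_k\,w_{n-1}\cL\,Q_k\cdots Q_k\,w_1\cL
\]
and
\[
a_k(n)=\max_w\|P_{k+1}A_k^w(n)P_{k+1}\|,\qquad a_k(0)=1,
\]
the maximum being over $k$-admissible sequences. Put $\ell_k=C_p2^k\log k$, where $C_p$ is large.

\subsection{Excursions of moderate length}

\begin{Lemma}\label{l.moderate}
Almost surely, for all large $k$ we have $a_k(n)\le e^{-2n}$ whenever $\ell_k\le n\le4^k$.
\end{Lemma}

\begin{proof}
Fix $n$, $w$ and two cells of $\cP_{k+1}$. Apply $A_k^w(n)$ to normalized volume on the first cell, and let $X$ be the mass that the result gives to the second. We claim that
\begin{equation}\label{e.second}
\EE X^2\le C\sigma_{k+1}^{-2d}e^{-6n}.
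\end{equation}

The number $X^2$ is an integral over pairs of paths of length $T=mn$, with respect to a signed measure. Each path follows $f$, except that after each step number $jm$, $1\le j<n$, it jumps according to the kernel $Q_k$. Record the $k$-sites of the $2T$ points $f_0(z_t)$ used by the two paths. Call a jump \emph{free} if the site used in the step just before it is more than $10\delta_k$ away from all the other recorded sites. Write $X^2=X'+X''$, where $X'$ is the contribution of the pairs with fewer than $\varepsilon_0n/2$ free jumps.

Consider a pair contributing to $X'$. The time just before a jump which is not free has a $C\delta_k$-neighbor. By Lemma~\ref{l.count}, with $\mathcal O(m)$ exceptions it has one which is at least $m$ away from the ends of the paths. By \eqref{e.prop}, this time and the next $m-1$ times are then not isolated. So the number of isolated times is at most $\varepsilon_0T/2+\mathcal O(m^2)$, and the pair is $\varepsilon_0$-recurrent. By \eqref{e.kick} and Proposition~\ref{p.tail},
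\[
\EE|X'|\le C\sigma_{k+1}^{-2d}\,C_1^{2n}e^{-\gamma_0mn}\le C\sigma_{k+1}^{-2d}e^{-6n}.
\]

To estimate $\EE X''$, fix the whole sequence of sites. This fixes the set $\mathcal F$ of free jumps. By (N$_1$), the parameter $\theta_{k,a}$ at the site $a$ of a free jump affects only the step just before that jump. These parameters are distinct, so we can average each of them within its own step.

By (N$_2$), the average turns the point mass at $f(z_t)$ into a density which is supported in a ball of radius $Cs_k$ and has Lipschitz constant at most $Cs_k^{-d-1}$. The operator $Q_k$ commutes with the $w_j$, and it takes such a density to a measure of norm at most $C\sigma_k/s_k=Cs_k$. At the other jumps we use $\|Q_k\|\le2$.

Now take absolute values of all the kernels. For fixed $\mathcal F$, sum over all sequences of sites, whether or not their set of free jumps is $\mathcal F$. The result is the total mass of a composition of positive kernels, so it is at most $4^n(Cs_k)^{|\mathcal F|}$. There are at most $4^n$ sets $\mathcal F$. Hence
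\[
|\EE X''|\le16^n(Cs_k)^{\varepsilon_0n/2}\le e^{-6n}
\]
for large $k$. This proves \eqref{e.second}.

There are at most $C\sigma_{k+1}^{-d}$ cells in $\cP_{k+1}$, and at most $(Cn\sigma_k^{-d})^p$ admissible sequences. Also $a_k(n)$ is at most the number of cells times the largest $|X|$. By Chebyshev's inequality,
\[
\PP\{a_k(n)>e^{-2n}\}\le Cn^p\sigma_{k+1}^{-(6+p)d}e^{-2n}.
\]
If $C_p$ is large, this is summable over $n\ge\ell_k$ and over $k$. The Borel--Cantelli lemma finishes the proof.
\end{proof}

\subsection{Excursions of arbitrary length}

The rest of the argument is deterministic. We fix parameters for which Lemma~\ref{l.moderate} holds for every $p$.

\begin{Proposition}\label{p.exc}
For every $p$, all large $k$ and all $n\ge0$, we have $a_k(n)\le e^{3\ell_k-n}$.
\end{Proposition}

\begin{proof}
Let $c_k=2-\sum_{j\ge k}j^{-2}$, so that $1\le c_k\le2$. We show that $a_k(n)\le e^{3\ell_k-c_kn}$. By Lemma~\ref{l.moderate} and the trivial bound $a_k(n)\le2^n$,
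\begin{equation}\label{e.base}
a_k(n)\le e^{3\ell_k-2n}\qquad\text{for }n\le4^k .
\end{equation}
We argue by induction on $n$ and, for fixed $n$, by downward induction on $k$. The latter starts from \eqref{e.base}.

Let $n>4^k$. At each of the places $1,\dots,n-1$ in $A^w_k(n)$, write $Q_k=Q_{k+1}+D_k$, where $D_k=P_{k+1}-P_k$, and expand. Let $j$ be the last place at most $4^k$ where $D_k$ is chosen, with $j=0$ if there is none. Let $j'$ be the first place greater than $4^k$ where $D_k$ is chosen, with $j'=n$ if there is none.

Between $j$ and $j'$ we have an excursion operator of level $k+1$. Summing over the choices before $j$ and after $j'$ gives back excursion operators of level $k$. We have $D_k=P_{k+1}D_kP_{k+1}$ and $\|D_k\|\le2$, and pieces of $k$-admissible sequences are $(k+1)$-admissible. Therefore
\[
a_k(n)\le4\sum_{j\le4^k<j'\le n}a_k(n-j')\,a_{k+1}(j'-j)\,a_k(j).
\]
By \eqref{e.base} and the induction hypotheses, the right side is at most
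\[
e^{3\ell_k-c_kn}\cdot4(4^k+1)e^{3\ell_k+3\ell_{k+1}}\sum_{j'>4^k}e^{-j'/k^2}.
\]
The second factor is less than $1$ for large $k$, because $4^k/k^2$ is much larger than $\ell_{k+1}$.
\end{proof}

\section{Physical measures and decay of correlations}\label{s.phys}

\subsection{The renewal equation}

\begin{Lemma}\label{l.renewal}
There are a finite subset $\Sigma$ of the unit circle, $1<\rho<2$ and $d_0\ge1$ such that, for all large $k$,
\[
P_k\cL^nP_k=\sum_{\lambda\in\Sigma}\lambda^n\Pi_{k,\lambda}+\mathcal O(e^{C\ell_k}\rho^{-n}),
\]
where each $\Pi_{k,\lambda}$ has norm at most $1$ and rank at most $d_0$.
\end{Lemma}

\begin{proof}
Take $p=0$, and let Proposition~\ref{p.exc} hold for $k\ge k_0$. Set
\[
E_k(\zeta)=\sum_{n\ge1}\zeta^nP_{k+1}A_k(n)P_{k+1},\qquad R_k(\zeta)=\sum_{n\ge0}\zeta^nP_k\cL^nP_k .
\]
The first series is holomorphic for $|\zeta|<e$, and it is $\mathcal O(e^{3\ell_k})$ for $|\zeta|\le2$.

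Insert $I=P_k+Q_k$ between the factors of $\cL^n$. Splitting at one extreme occurrence of $P_k$, or at both, gives
\[
R_k=P_k+P_kE_kR_k,\qquad R_{k+1}=P_{k+1}+E_k+E_kR_kE_k .
\]
The first identity, with $k=k_0$, is a finite linear system. It shows that $R_{k_0}$ is meromorphic for $|\zeta|<e$. Since $\|R_{k_0}(\zeta)\|\le(1-|\zeta|)^{-1}$ in the unit disc, there are no poles in that disc and the poles on the unit circle are simple. Call them $\lambda^{-1}$, $\lambda\in\Sigma$, and choose $\rho$ so that there are no other poles in $|\zeta|\le\rho$.

By the second identity, every $R_k$ is meromorphic in this disc with at most the same simple poles. Its residues have rank at most $d_0=\#\cP_{k_0}$, and norm at most $1$ by the same bound in the unit disc. On $|\zeta|=\rho$ the second identity gives
\[
\|R_{k+1}\|\le Ce^{6\ell_k}(1+\|R_k\|).
\]
As $\ell_k$ grows geometrically, $\|R_k\|\le e^{C\ell_k}$ on that circle. Cauchy's formula gives the result.
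\end{proof}

Write $F=f^m$. Given $\eta$-H\"older functions $\varphi,\psi_1,\dots,\psi_p$, times $0\le n_1\le\dots\le n_p$ and $0\le j<p$, put
\[
\Phi=\prod_{l\le j}\psi_l\circ F^{n_l},\qquad\Psi=\prod_{l>j}\psi_l\circ F^{n_l},\qquad
u(n)=\int_\Omega\varphi\,\Phi\,(\Psi\circ F^n)\,d\leb .
\]

\begin{Proposition}\label{p.corr}
There are numbers $u_\lambda$, $\lambda\in\Sigma$, such that
\[
\Big|u(n)-\sum_{\lambda\in\Sigma}u_\lambda\lambda^n\Big|\le Ce^{-c'n}\|\varphi\|_\eta\prod_l\|\psi_l\|_\eta ,
\]
where $C,c'>0$ depend on $p$ and $\eta$ but not on the times $n_l$. For $p=1$ and $n_1=0$, each $u_\lambda$ is a bilinear form in $(\varphi,\psi_1)$ of rank at most $d_0$.
\end{Proposition}

\begin{proof}
Assume that all the norms are at most $1$. Replacing each function by its averages on the cells of $\cP_k$ changes $u(n)$ by $\mathcal O(\sigma_k^\eta)$, uniformly in $n$. The new expression is a combination of $e^{\mathcal O(\ell_k)}$ terms in which all the functions are indicators of cells.

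Each such term is the total mass of a product of operators $w_l\cL$, with $k$-admissible $w$, applied to a measure fixed by $P_k$. We may add a final factor $P_k$. The product contains a block $\cL^n$ without weights, which we call the gap. Let $\nu$ be the measure at the start of the gap, and let $\xi$ be the functional applied at its end.

Insert $I=P_k+Q_k$ at the $n+1$ places of the gap, and split at the first and the last $P_k$. The term becomes
\[
\xi(Q_k\cL)^nQ_k\nu+\sum_{l+l'\le n}\xi_{l'}\,P_k\cL^{n-l-l'}P_k\,\nu_l,
\qquad \nu_l=P_k(\cL Q_k)^l\nu,\quad\xi_{l'}=\xi(Q_k\cL)^{l'}P_k .
\]
To estimate $\nu_l$ for $l\ge1$, insert $I=P_k+Q_k$ also at the places before the gap, and split at the last $P_k$ among them. The part before that place has norm at most $1$, and the part after it is an excursion of length at least $l$. By Proposition~\ref{p.exc}, $\|\nu_l\|\le Ce^{3\ell_k-l}$. In the same way $\|\xi_{l'}\|\le Ce^{3\ell_k-l'}$, and the first term is $\mathcal O(ne^{3\ell_k-n})$.

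Together with Lemma~\ref{l.renewal}, this gives, for all large $k$ and all $n$,
\[
u(n)=\sum_{\lambda\in\Sigma}u_{k,\lambda}\lambda^n+\mathcal O\big(e^{C\ell_k}\rho^{-n}+\sigma_k^\eta\big).
\]
Hence the Ces\`aro limits $u_\lambda$ of $\lambda^{-n}u(n)$ exist and are within $C\sigma_k^\eta$ of $u_{k,\lambda}$. Now choose the largest $k$ with $e^{C\ell_k}\le\rho^{n/2}$. Then $\log(1/\sigma_k)$ is comparable to $n$, and the estimate follows. The last assertion holds because $u_\lambda$ is a limit of the forms given by the $\Pi_{k,\lambda}$.
\end{proof}

\subsection{The physical measures}

Take $p=1$ and $n_1=0$. Since $|u_\lambda|\le\|\varphi\|_{L^1}\|\psi\|_\infty$, we can write $u_\lambda=\int_\Omega\varphi\,\psi_\lambda\,d\leb$ with $\psi_\lambda\in L^\infty(\Omega)$. The map $\psi\mapsto\psi_\lambda$ has finite rank and extends to complex continuous functions. Moreover $\psi_\lambda\circ F=\lambda\psi_\lambda$, and
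\[
\psi\circ F^n-\sum_{\lambda\in\Sigma}\lambda^n\psi_\lambda\longrightarrow0\quad\text{weakly}^*\text{ in }L^\infty(\Omega).
\]
Put $\psi^*=\sum_\lambda\psi_\lambda$, and let $\cH$ be the finite dimensional space of all the $\psi^*$. It contains every $\psi_\lambda$, because $(\psi\circ F^j)^*=\sum_\lambda\lambda^j\psi_\lambda$ for all $j$. Choose $t_j\to\infty$ with $\lambda^{t_j}\to1$ for all $\lambda\in\Sigma$. Then $\psi^*$ is the weak$^*$ limit of $\psi\circ F^{t_j}$. It follows that $\cH$ contains the constants and is invariant under complex conjugation and under composition with $f$.

\begin{Lemma}
The space $\cH$ is an algebra.
\end{Lemma}

\begin{proof}
For H\"older $\varphi,\psi,\psi'$, consider
\[
I_{j,l}=\int_\Omega\varphi\,(\psi\circ F^{t_j})(\psi'\circ F^{t_j+t_l})\,d\leb .
\]
As $l\to\infty$, this converges to $\int_\Omega\varphi\,(\psi\circ F^{t_j})((\psi')^*\circ F^{t_j})\,d\leb$. The convergence is uniform in $j$ by Proposition~\ref{p.corr}. Since $(\psi')^*\circ F^{t_j}\to(\psi')^*$ in norm, the last integral tends to $\int_\Omega\varphi\,\psi^*(\psi')^*\,d\leb$ as $j\to\infty$.

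For fixed $l$, on the other hand, $I_{j,l}$ tends to $\int_\Omega\varphi\,(\psi\cdot\psi'\circ F^{t_l})^*\,d\leb$ as $j\to\infty$. By uniformity the two limits commute. So $\psi^*(\psi')^*$ is a weak$^*$ limit of elements of $\cH$, and it belongs to $\cH$.
\end{proof}

Thus $\cH$ is spanned by the indicators of a finite partition $B_1,\dots,B_s$ of $\Omega$ into sets of positive volume. Composition with $F$ is invertible on $\cH$, so composition with $f$ is an automorphism of $\cH$ and permutes these indicators. Let $q$ be a multiple of $m$ such that $g=f^q$ fixes each of them.

Then $\lambda^{q/m}=1$ whenever some $\psi_\lambda$ is nonzero. Hence, for every continuous $\psi$,
\[
\psi\circ g^n\longrightarrow\psi^*=\sum_{i=1}^s\mu_i(\psi)\,1_{B_i}\qquad\text{weakly}^* .
\]
This defines $g$-invariant probability measures $\mu_i$, which are supported in the attractor and permuted by $f$. They are distinct, because the $\psi^*$ fill $\cH$.

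In Proposition~\ref{p.corr}, the sequence $u(n)$ now converges along the multiples of $q/m$. So the trigonometric sum is constant along these multiples. With $\Phi$ and $\Psi$ defined using $g$ instead of $F$, we obtain
\begin{equation}\label{e.final}
\Big|\int_\Omega\varphi\,\Phi\,(\Psi\circ g^n-\Psi^*)\,d\leb\Big|\le Ce^{-c'n}\|\varphi\|_\eta\prod_l\|\psi_l\|_\eta ,
\end{equation}
uniformly in the times $n_l$.

We can now finish the proof of Theorem~\ref{t.A}.

\emph{Item (1).} Let $\psi$ be real and H\"older continuous, and put $\bar\psi_n=\psi\circ g^n-\psi^*$. For $l\le n$, inequality \eqref{e.final} gives
\[
\int_\Omega(\psi\circ g^l)\,\bar\psi_n\,d\leb=\mathcal O(e^{-c'(n-l)}).
\]
Next apply \eqref{e.final} with $\Phi=1$ and $\Psi=\psi\cdot(\psi\circ g^t)$, and let $t\to\infty$ along a subsequence for which $\int_\Omega\Psi^*d\leb$ converges. This shows that $\int_\Omega\psi^*(\psi\circ g^n)\,d\leb$ is a constant plus $\mathcal O(e^{-c'n})$. Letting $n\to\infty$, we see that the constant is $\int_\Omega(\psi^*)^2d\leb$. So $\int_\Omega\psi^*\bar\psi_n\,d\leb=\mathcal O(e^{-c'n})$. The two estimates give
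\[
\int_\Omega\Big(\frac1n\sum_{l<n}\bar\psi_l\Big)^2d\leb=\mathcal O(1/n).
\]
The averages therefore tend to zero almost everywhere along the squares. Since $\psi$ is bounded, they do so along all integers. Using a countable dense set of functions $\psi$, we conclude that almost every point of $B_i$ is in the basin of $\mu_i$.

\emph{Item (2).} This is \eqref{e.final} with $p=1$ and $n_1=0$.

\emph{Item (3).} The indicators of the $B_i$ are linearly independent. So, given $i$, there is a H\"older function $\varphi$ with integral $1$ on $B_i$ and integral $0$ on the other sets of the partition. Replace all the times $n_l$ in \eqref{e.final} by $n_l+t$, and let $t\to\infty$. We get
\[
\big|\mu_i\big(\Phi\,(\Psi\circ g^n)\big)-\mu_i(\Phi)\mu_i(\Psi)\big|\le Ce^{-c'n}\prod_l\|\psi_l\|_\eta .
\]
Applying this to one gap at a time gives item (3).

By the reduction in Section~\ref{ss.cones}, Theorem~\ref{t.A} is proved. \qed

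\section{Application}\label{s.appl}

Here we prove Corollary~\ref{c.C}.

Bonatti, D\'iaz and Pujals \cite{BDP} proved that every robustly transitive diffeomorphism has a nontrivial dominated splitting $TM=E_1\oplus\dots\oplus E_l$ in which $E_1$ uniformly contracts volume and $E_l$ uniformly expands volume. Take $E^{cu}=E_l$, and let $E^{cs}$ be the sum of the other bundles. Then Theorem~\ref{t.A} applies with $K=U=M$, which gives item (1).

Now let $f$ preserve volume and have a nontrivial dominated splitting $TM=E^{cs}\oplus E^{cu}$. Let $J^{cs}_n$ and $J^{cu}_n$ be the Jacobians of $f^n$ on the two bundles. The angle between the bundles is bounded below, so $J^{cs}_nJ^{cu}_n\ge1/C$. Domination gives
\[
(J_n^{cs})^{1/\dim E^{cs}}\le C\lambda^n(J_n^{cu})^{1/\dim E^{cu}} .
\]
Hence $J_n^{cu}$ grows exponentially, uniformly on $M$, and Theorem~\ref{t.A} applies again. Each basin $B_i$ is invariant under $g$, and $g$ preserves volume. Integrating Birkhoff averages over $B_i$ shows that $\mu_i$ is the normalized restriction of volume to $B_i$. This gives item (2). \qed

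\medskip
In particular, the conclusions hold for almost every map in the open classes of \cite{BV} which have no uniformly hyperbolic direction.

The examples of \cite[Appendix]{ABV}, to which the results of \cite{AL} were applied, are derived from Anosov diffeomorphisms. They are subject to four conditions: invariant cone fields, volume expansion along $E^{cu}$, uniform expansion outside a small region, and weak contraction inside that region. The last two conditions provide the tail of hyperbolic times. By Theorem~\ref{t.A}, for almost every map with such a dominated splitting they are not needed: volume expansion along $E^{cu}$ already gives finitely many physical measures with exponential decay of correlations, up to a period.

\end{document}
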